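\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\X}{\mathbb X}
\newcommand{\one}{\mathbf 1}\renewcommand{\O}{\mathcal O}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}\newcommand{\cE}{\mathcal E}
\newcommand{\fA}{\mathfrak A}\newcommand{\fd}{\mathfrak d}\newcommand{\w}{\mathbf w}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\U}{U}
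\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\red}{red}\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Eis}{Eis}\DeclareMathOperator*{\Res}{Res}

\title{A quartic analogue of Gross's conjecture: the dihedral case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Waldspurger's theorem recovers the central values of the quadratic twists of a cusp form on $\PGL_2$ from Fourier coefficients on the metaplectic group, and Gross's conjecture does the same for cubic twists using $\mathsf G_2$. We prove a formula of this kind for quartic twists. Let $\tau$ be a dihedral cuspidal representation with $L(\frac12,\Sym^3\tau)\neq0$, subject to a mild local hypothesis. We construct a square-integrable automorphic form on split $\mathsf F_4$ whose Fourier coefficient at a quartic field $E$ has squared absolute value $L(\frac12,\tau\otimes V_E)$, whenever $E$ satisfies explicit local root number conditions. Fields with Galois group $S_4$ are included.
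\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}
Let $\tau$ be a cuspidal automorphic representation of $\PGL_2$ over $\Q$. For a number field $E$, define $V_E$ by $\Ind_E^\Q\one=\one\oplus V_E$. When $E$ runs over quadratic fields, Waldspurger \cite{Wa81} showed that square roots of the numbers $L(\frac12,\tau\otimes V_E)$ are the Fourier coefficients of a single automorphic form. Gross conjectured the same for cubic fields, with the group $\mathsf G_2$ \cite{Li}. Baki\'c--Horawa--Li-Huerta--Sweeting \cite{BHLS} proved this for dihedral $\tau$.

In this paper we show that the phenomenon continues to \emph{quartic} fields, where the relevant group is $\mathsf F_4$. We prove the formula for dihedral $\tau$.

\subsection{Fourier coefficients on $\mathsf F_4$}
Let $G$ be the split group of type $\mathsf F_4$, with long simple roots $\alpha_1,\alpha_2$ and short simple roots $\alpha_3,\alpha_4$. Let $P=MN$ be the maximal parabolic subgroup obtained by omitting $\alpha_2$. Then $M=(\GL_3\times\GL_2)/\mathbb G_m$, and $(g,g')$ acts on $N/[N,N]$ by $(\det g)^{-1}g'\otimes\Sym^2g$. The dual space $\X$ consists of pairs of ternary quadratic forms. We write a pair as a function $x(r,y)$ which is linear in $r\in\Q^2$ and quadratic in $y\in\Q^3$. An automorphic form $\mathcal F$ on $G$ has Fourier coefficients
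\[\mathcal F_x(g)=\int_{[N]}\mathcal F(ng)\psi(-\langle x,n\rangle)\,dn\qquad(x\in\X(\Q)).\]

By Wright--Yukie \cite{WY}, the generic $M(\Q)$-orbits in $\X(\Q)$ correspond to \'etale quartic algebras. By Bhargava \cite{Bh04}, a pair with integer coefficients determines a quartic ring with the same discriminant, and the ring of integers of a quartic field $E$ comes from a pair $x_E$ that is unique up to $M(\Z)$. For each of the three \'etale quartic $\R$-algebras $A$, fix a pair $x_A$ of discriminant $\pm1$. Choose $m_E\in M(\R)$ with $m_Ex_A=x_E$, where $A\cong E\otimes\R$, and put
\[a_E(\mathcal F)=|\Delta_E|^{5/4}\,\mathcal F_{x_E}(m_E).\]
The power of the discriminant here equals $\delta_P(m_E)^{-1/2}$.

\subsection{The quartic formula}
Let $K$ be a quadratic field, real or imaginary, with quadratic character $\omega$. Let $\chi$ be a unitary Hecke character of $K$ of infinite order with $\chi|_{\A^\times}=\omega$, and let $\tau$ be its automorphic induction. We assume throughout that
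\begin{itemize}
\item $L(\frac12,\Sym^3\tau)=L(\frac12,\chi)L(\frac12,\chi^3)$ is nonzero;
\item $\chi_p^2\neq1$ at every prime $p$ where $\tau$ is ramified.
\end{itemize}
Let $\Pi_v$ be the Langlands quotient of $\Ind_P^G\big((\Sym^2\tau_v\boxtimes\tau_v)\otimes\delta_P^{1/10}\big)$, and let $\Pi=\bigotimes'_v\Pi_v$. In Arthur's terms, $\Pi$ is attached to the nilpotent orbit $A_2+\widetilde A_1$, with $\tau$ placed in the centralizer $\SL_2$.

Call $E$ \emph{admissible at $v$} if
\begin{equation}\label{eq:adm}
\epsilon(\tfrac12,\tau_v\otimes\Ind_{E_v}^{\Q_v}\one)\cdot(\Delta_E,-1)_v=\epsilon(\tfrac12,\Sym^3\tau_v),
\end{equation}
and \emph{admissible} if this holds for all $v$. Both sides equal $1$ when $\tau_v$ is a principal series. At the finitely many other places, the left side takes both signs on the algebras $\Q_v^2\times\Q_v[\sqrt d]$ \cite{Wa91}. Hence a positive proportion of $S_4$-quartic fields are admissible \cite{Bh05}.

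\begin{theorem}\label{thm:main}
The representation $\Pi$ occurs in the discrete spectrum of $G$. It contains a smooth vector $\mathcal F$, spherical at every $p\geq5$ where $\tau$ is unramified, with the following properties. The coefficient $\mathcal F_x$ vanishes on $M(\R)$ unless $x$ has integer coefficients, and for every quartic field $E$ not containing $K$,
\[|a_E(\mathcal F)|^2=\begin{cases}L(\frac12,\tau\otimes V_E)&\text{if $E$ is admissible,}\\0&\text{otherwise.}\end{cases}\]
\end{theorem}

For example, the hypotheses hold for the elliptic curve $\mathcal C:X^3+Y^3=Z^3$. Indeed, $\chi$ and $\chi^3$ correspond to the eta products $\eta(3z)^2\eta(9z)^2$ and $\eta(3z)^8$, which are positive on the imaginary axis, and $\chi_3(-1)=-1$ forces $\chi_3^2\ne1$. In this case $|a_E(\mathcal F)|^2=L(\mathcal C/E,1)/L(\mathcal C/\Q,1)$ for admissible $E$.

\begin{remark}
The form $\mathcal F$ is residual, not cuspidal. We expect that the cuspidal members of its Arthur packet account for the other sign conditions, and that the formula holds for non-dihedral $\tau$. We prove neither statement. Our main local result, Theorem \ref{thm:jacquet}, does hold for arbitrary unramified inducing data.
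\end{remark}

\subsection{Related work}
Besides \cite{BHLS}, Pollack \cite{Po} and Kim--Yamauchi \cite{KY} obtained results on Gross's conjecture for cubic algebras that are not fields. Jiang--Rallis \cite{JR} computed the Fourier coefficients of degenerate Eisenstein series on $\mathsf G_2$ in terms of $\zeta_E/\zeta$. The idea of treating quartic and quintic fields through $\mathsf F_4$ and $\mathsf E_8$ goes back to their work and to \cite{WY}. Ginzburg \cite{Gi} studied the nonvanishing of the coefficients $\mathcal F_x$, which belong to the orbit $F_4(a_3)$. We know of no earlier formula relating these coefficients to central values of twists of a cusp form.

One reason to expect Theorem \ref{thm:main} is the theorem of Fu--Juteau--Levy--Sommers \cite{FJLS} that the slice to $A_2+\widetilde A_1$ in the closure of $F_4(a_3)$ is $(\C^2\otimes\C^3)/S_4$.

Our last step, which evaluates a unitary torus period by a seesaw and the work of Yang \cite{Yang}, is modeled on \cite[\S2]{BHLS}. There the torus period comes from an exceptional theta correspondence. No such correspondence is known between $\mathrm{PU}_4$ and $\mathsf F_4$, so we reach the period differently.

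\subsection{Idea of proof}
We realize $\Pi$ as the residue at $(u,t)=(1,1)$ of an Eisenstein series in two variables. Its Fourier coefficient at $x_E$ is not an Euler product. It is obtained by evaluating an automorphic form on $M$, which is built from vector-valued Jacquet integrals.

We first show that the unramified Jacquet integral is a sum over self-dual $\O_E$-lattices in $E^2$, for every $p\geq5$ and any ramification of $E$. The proof is in the spirit of Casselman--Shalika \cite{CS} and Chinta--Gunnells \cite{CG}. Both sides satisfy a functional equation for $\alpha_2$, and an extremal term in their difference would produce an order strictly larger than $\O_E$.

We then group the lattices according to elements of $E$ of trace zero. Each group is the integral over $[\PGL_2]$ of a cusp form against a Klingen Eisenstein series on $\GSp_4$, whose residue at $t=1$ is a theta series for $K$. A version of Eichler's commutation relation converts symplectic $\O_E$-lattices into Hermitian $\O_{K\otimes E}$-lattices. The result is the torus period of an Eisenstein series on $\U_4$. Its residue at $u=1$ is a theta lift from $\U_1$, to which Yang's formula applies.

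\subsection*{Outline}
Section \ref{s:theta} collects the theta lifts and the torus period. In \S\ref{s:formulas} we prove Theorem \ref{thm:main}, assuming three local statements. These are proved in \S\ref{s:unram} and \S\ref{s:ram}.

\subsection*{Notation}
Write $\Nm$ for the norm of $K$, $K^1$ for its kernel, and $|a|_K=|\Nm a|$. Let $\psi$ be the standard character of $\Q\backslash\A$, and write $[H]=H(\Q)\backslash H(\A)$. Let $\tau_2$ be the automorphic induction of $\chi^2$, so that $\Sym^2\tau=\tau_2\boxplus\omega$.

A prime is \emph{good} if $\tau$ is unramified there. At good primes, Haar measures give the integral points volume $1$. Let $S$ consist of $2$, $3$, $\infty$ and the primes that are not good. The letter $C$ denotes a nonzero constant depending only on $\chi$, which may change from line to line. Archimedean representations are smooth of moderate growth, and we use \cite{La} for Eisenstein series with smooth sections.

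\section{Theta lifts and torus periods}\label{s:theta}
In \S\ref{ss:weil} we fix conventions for Weil representations. In \S\ref{ss:klingen} and \S\ref{ss:unitary} we identify two residues of Eisenstein series with theta lifts, and in \S\ref{ss:period} we compute the torus period of the second.

\subsection{Weil representations}\label{ss:weil}
For a symplectic space $Y$ over $\Q_v$, let $\Omega(Y)$ be the Weil representation of $\Sp(Y)\times\mathrm O(K_v)$. A similitude $g:Y\to Y'$ with multiplier $\Nm(a)^{-1}$ gives an isometry $g\otimes a$, and hence a unitary isomorphism $(g,a):\Omega(Y)\to\Omega(Y')$.

Suppose that $Y=\Q_v^2\otimes V=e_1V\oplus e_2V$, where $V$ is a quadratic space of even dimension with a volume form. Then $\Omega(Y)=\mathcal S(K_v\otimes V)$, and
\begin{itemize}
\item $h\in\GL(e_1V)$ acts by $\omega(\det h)|\det h|^{-1}\phi(h^{-1}y)$;
\item the unipotent element $e_1y\mapsto e_1y+e_2by$ acts by $\psi((by,\bar y))\phi(y)$;
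\item $(\mathrm{diag}(1,\Nm a^{-1}),a)$ acts by $|a|_K^{-\dim V/2}\phi(a^{-1}y)$.
\end{itemize}
The pairs $(g,a)$ with $g\in\GL_2$, modulo the scalars $(c,c^{-1})$, form $\U(1,1)$. In this way $\Omega(Y)$ is the Weil representation of $\U(1,1)\times\U(K_v\otimes V)$ with trivial splitting characters.

Let $p$ be good. A lattice $\Lambda\subset Y$ has \emph{multiplier} $\nu$ if it is self-dual for $\nu^{-1}\langle-,-\rangle$. If $\nu\Nm(a)$ is a unit, write $\phi_{\Lambda,a}$ for the image of the standard spherical vector under $(g,a)$, where $g$ carries the standard lattice to $\Lambda$. For $\Lambda=e_1B\oplus e_2B'$ we have
\begin{equation}\label{eq:phi}
\phi_{\Lambda,a}=\omega(\det B)\vol(a\O_K\otimes B)^{-1/2}\,\one_{a\O_K\otimes B}.
\end{equation}

\subsection{A residue on $\GSp_4$}\label{ss:klingen}
Let $\dim Y=4$. Define $I_v(t,Y)$ to be the space of smooth $\tau_v$-valued functions of a nonzero $y\in Y$ and a basis $\mathbf y$ of $y^\perp/\Q_vy$ such that
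\[f(ya^{-1},\mathbf yg'^{-1})=\omega(a)\,|a^2/\det g'|^{(t+2)/2}\,\tau_v(g')f(y,\mathbf y).\]
This is the Klingen induction of $\omega|\cdot|^t$ and $\tau_v$, and it is functorial for similitudes. Write $f_\Lambda$ for the spherical section attached to a lattice $\Lambda$ with a multiplier.

Let $\Omega(Y)_\chi$ be the quotient of $\Omega(Y)$ on which $\chi(a)(1,a)$ acts trivially for $a\in K_v^1$. A similitude $g$ with multiplier $\Nm(a)^{-1}$ acts on these quotients by $\chi(a)(g,a)$. Writing $cY$ for $Y$ with its form scaled by $c$, we get a representation
\[\Theta_v(Y)=\bigoplus_{c\in\Q_v^\times/\Nm K_v^\times}\Omega(cY)_\chi\]
of $\GSp(Y)$. It is unitary for the form $\int_{K_v^1}\chi(a)\langle(1,a)\phi,\phi'\rangle\,da$. The next lemma is classical \cite{So}.

\begin{lemma}\label{lem:klingen}
There are maps $\pr=(\pr_c):I_v(1,Y)\to\Theta_v(Y)$, functorial in $Y$ and with irreducible image, with the following properties.
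\begin{enumerate}
\item The image is $\Theta_v(Y)$ if $\chi_v^2\neq1$. Otherwise it is the subspace fixed by the conjugation of $K_v$.
\item At good primes, $\pr_1f_\Lambda=\chi(a)\phi_{\Lambda,a}$ if the multiplier of $\Lambda$ is a norm, and $\pr_1f_\Lambda=0$ otherwise.
\item For $Y=\Q^2\otimes V$,
\[\Res_{t=1}\Eis(f)(1)=C\sum_{c\in\Q^\times/\Nm K^\times}\int_{[K^1]}\chi(a)\sum_{y\in K\otimes V}\big((1,a)\pr_cf\big)(y)\,da.\]
\end{enumerate}
\end{lemma}
\begin{proof}
The analogue of $\Theta_v$ for $\GL_2$ is $\tau_v$, so reduction along an isotropic line gives a nonzero map $j:\Theta_v\to I_v(-1)$. The irreducible representations of $\mathrm O(K_v)$ over $\chi_v$ have irreducible lifts to $\Sp_4$, and all of them except $\det$ occur already for $\SL_2$. Thus $(\ker j)^\perp$ is the space described in (1). It is semisimple, so $j$ maps it onto the unique irreducible subrepresentation of $I_v(-1)$. That subrepresentation is the image of the intertwining operator $\mathcal M$ on the standard module $I_v(1)$. Take $\pr$ to be $j^{-1}\mathcal M$, rescaled so that (2) holds.

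The global intertwining operator has a simple pole at $t=1$, coming from $\zeta(t)L(t,\chi^2)$. So for a suitable $C$, the two sides of (3) define square-integrable forms with equal constant terms. It remains to see that both are orthogonal to cusp forms. This is clear for the residue. If a cusp form on $\Sp_4$ pairs nontrivially with the lift of an irreducible representation of $\mathrm O(K)$, then that lift is cuspidal \cite{Moe}. But the representations at hand have no local component $\det$, so they lift nontrivially to $\SL_2$, and their lifts to $\Sp_4$ are not cuspidal.
\end{proof}

\subsection{A residue on $\U_4$}\label{ss:unitary}
Let $\GL_2(\A)^+$ be the subgroup where the determinant is a norm from $\A_K^\times$. At nonsplit places $\tau_{2,v}$ has two constituents under $\GL_2(\Q_v)^+$. Multiplication by $\omega\circ\det$ acts by a sign on each global constituent of $\tau_2$, and this sign changes when one local constituent is changed. We can therefore fix a constituent $\tau_2^+=\bigotimes'\tau_{2,v}^+$ whose forms are supported on $\GL_2(\Q)\GL_2(\A)^+$, and which contains the spherical vector $\varphi_0$ at every good prime.

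Then $\tau_2^+\boxtimes\chi$ is a cuspidal representation of $\U(1,1)$ with parameter $\chi^3\oplus\chi^{-1}$. For a Hermitian plane $\cV$, consider the theta lift
\begin{equation}\label{eq:vartheta}
\vartheta(\varphi\otimes\phi)(k)=\int_{[\U(1,1)]}\varphi(g)\chi(a)\sum_{y\in\cV}\big((g,a)\phi\big)(k^{-1}y)\,d(g,a).
\end{equation}
By epsilon dichotomy \cite{HKS,Pa}, the local lift is nonzero for exactly one plane $\cV_{0,v}$, which is split if and only if $\epsilon(\frac12,\Sym^3\tau_v)=1$. Since $L(\frac12,\Sym^3\tau)\neq0$, these planes come from a global plane $\cV_0$, and the Rallis inner product formula \cite{Yam} shows that the lift to $\U(\cV_0)$ is nonzero. This lift is an irreducible tempered cuspidal representation $\pi$ with parameter $\chi\oplus\chi^{-3}$ and central character $\chi^{-1}$. The same formula gives $\vartheta=\otimes\vartheta_v$, where up to a positive constant
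\begin{equation}\label{eq:rallis}
\|\vartheta_v(\varphi\otimes\phi)\|^2=\int_{\PGL_2(\Q_v)^+}\langle g\varphi,\varphi\rangle\langle g\phi,\phi\rangle_{\Theta_v}\,dg.
\end{equation}

Let $\cW_0$ be the sum of $\cV_0$ and a hyperbolic plane. For a space isometric to $\cW_{0,v}$, let $I'_v(u)$ consist of the smooth $\pi_v$-valued functions $F(e,\iota)$, where $e$ spans an isotropic $K_v$-line and $\iota:e^\perp/K_ve\to\cV_{0,v}$ is an isometry, such that
\begin{equation}\label{eq:F}
F(ae,k\iota)=\chi(a)^{-1}|a|_K^{-u-3/2}\pi_v(k)F(e,\iota).
\end{equation}
This is the normalized induction of $\chi|\cdot|_K^u\boxtimes\pi_v$, and it has trivial central character. At a good prime, a self-dual lattice $\fA$ gives the spherical section
\[F_\fA(e,\iota)=\chi(a)|a|_K^{u+3/2}\,\vartheta_p(\varphi_0\otimes\one_{\iota(\fA\cap e^\perp)}),\qquad\text{where }\fA\cap K_pe=a\O_Ke.\]

The function $L(s,\pi\times\chi^{-1})=\zeta_K(s)L(s,\chi^{-4})$ has a pole at $s=1$. Hence $\pi$ is the theta lift of a character of the unitary group of some skew-Hermitian line, with splitting character $\chi$ \cite{Yam,Wu}. This line is unramified at good primes. Indeed, at an inert good prime the two lines give the two constituents of one unramified principal series, and $\pi_p$ is the constituent that is spherical for a self-dual lattice.

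Let $\Omega'$ be the Weil representation of $\U(\cW_0)$ for this line and splitting character. The coinvariants $(\Omega'_v)_{K_v^1}$ are irreducible, and reduction along an isotropic line embeds them in $I'_v(-1)$. So they form the Langlands quotient of $I'_v(1)$. The argument for Lemma \ref{lem:klingen}(3), with \cite{Wu} in place of \cite{Moe}, now gives
\begin{equation}\label{eq:resU}
\Res_{u=1}\Eis(F)(g)=C\int_{[K^1]}\theta_\phi(ag)\,da,
\end{equation}
where $\phi_v\in\Omega'_v$ represents the image of $F_v$. Write $\langle F,F'\rangle$ for the semidefinite form $\int_{K_v^1}\langle a\phi,\phi'\rangle\,da$ on $I'_v(1)$.

\subsection{Torus periods}\label{ss:period}
For a quartic algebra $E$, put $E_K=K\otimes E$, and let $E_K^1$ be the kernel of the norm to $E$. For $\lambda\in E^\times$, let $\cW_\lambda$ be $E_K$ with the Hermitian form $\tr_{E_K/K}(\lambda y\bar y')$. Put $T_v=E_{K,v}^1/K_v^1$ and $[T]=[E_K^1]/[K^1]$. When $\cW_{\lambda,v}\cong\cW_{0,v}$, define
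\[\alpha_v(F,F')=\int_{T_v}\langle sF,F'\rangle\,ds=\int_{E^1_{K,v}}\langle s\phi,\phi'\rangle\,ds.\]

The restriction of $\Omega'$ to $E_K^1$ is the Weil representation in one variable over $E$, with splitting character $\chi_E=\chi\circ\Nm_{E_K/K}$; see \cite[\S2.2]{BHLS}. By \cite[Proposition 3.4]{Ro}, there is a trace zero $\delta\in K^\times$, determined by our line, such that the trivial character occurs at $v$ exactly when
\[\omega_{E_{K,w}/E_w}(\lambda)=\epsilon\big(\tfrac12,\chi_{E,w},\psi(\tr\delta\,\cdot)\big)\qquad\text{for all }w\mid v.\]
In that case $\alpha_v\neq0$. Let $\lambda_v^0$ be the class of $\lambda$ modulo norms defined by these equations. At a good prime it is the class for which $\cW_\lambda$ has a self-dual $\O_{E_K}$-lattice.

\begin{prop}\label{prop:period}
Let $E$ be an admissible quartic field not containing $K$. Then the $\lambda_v^0$ come from a unique global class $\lambda^0$, and $\cW_{\lambda^0}\cong\cW_0$. Suppose that $\cW_\lambda\cong\cW_0$, and that $F=\otimes F_v$, where for $p\notin S$ the section $F_p$ is attached to a self-dual $\O_{E_K}$-lattice. Then $\int_{[T]}\Res_{u=1}\Eis(F)$ vanishes unless $\lambda=\lambda^0$. If $\lambda=\lambda^0$, then
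\[\Big|\int_{[T]}\Res_{u=1}\Eis(F)\Big|^2=C\,|\Delta_E|^{1/2}L(\tfrac12,\tau\otimes V_E)\prod_{v\in S}c_v(E_v)\,\alpha_v(F_v,F_v),\]
where $c_v(E_v)>0$ depends only on $E_v$ and the measure on $T_v$.
\end{prop}
\begin{proof}
The determinant of $\cW_{\lambda}$ is $\Delta_E\Nm_{E/\Q}\lambda$. For $\lambda=\lambda_v^0$, its image under $\omega_v$ is $\omega_v(\Delta_E)\prod_{w\mid v}\epsilon(\frac12,\chi_{E,w},\psi(\tr\delta\,\cdot))$. By the inductivity of root numbers and the Fr\"ohlich--Queyrut theorem, this is the left side of \eqref{eq:adm}. The right side is $\omega_v(\det\cW_0)$. So $\cW_{\lambda_v^0}\cong\cW_{0,v}$, except possibly when $K_v=\C$.

In that case $\epsilon(\frac12,\Sym^3\tau_v)=-1$, so $\cV_{0,v}$ is definite, and admissibility means that $E_v=\R^2\times\C$. Write $\chi(k)=k^l$ for $k\in\C^1$. On a definite space of dimension $d$, the Weil representation has central characters $k^{dl/2\pm(j+d/2)}$ with $j\geq0$, the sign being given by the signature. Both the trivial character for $d=1$ and the character $k^{-l}$ for $d=2$ require the sign opposite to that of $l$. Hence the signatures of $\cW_{\lambda^0_v}$ and $\cW_{0,v}$ agree.

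The product of \eqref{eq:adm} over all $v$ gives $\epsilon(\frac12,\chi_E)=1$, so $\lambda^0$ exists. It is unique by the Hasse norm theorem.

By \eqref{eq:resU}, the period is a constant times $\int_{[E_K^1]}\theta_\phi$, which vanishes unless $\lambda=\lambda^0$. This integral is the value at $1$ of a theta lift from $\U_1$ to $\U_1$ over $E$, and that lift is a multiple of a character. So by the inner product formula \cite{Yang}, its squared absolute value is
\[C\vol([E_K^1])\,\frac{L^S(\frac12,\chi_E)}{L^S(1,\omega_{E_K/E})}\prod_{v\in S}\alpha_v(F_v,F_v).\]
As in \cite[\S2.6]{BHLS}, the volume equals $|\Delta_E|^{1/2}L^S(1,\omega_{E_K/E})$ up to local factors at $S$. Finally, $L(\frac12,\chi_E)=L(\frac12,\chi)L(\frac12,\tau\otimes V_E)$.
\end{proof}

\section{Formulas for Fourier coefficients}\label{s:formulas}
In \S\ref{ss:quartic} we describe $x_E$ in symplectic terms, and in \S\ref{ss:residual} we construct $\Pi$. In \S\ref{ss:local} we introduce our local vectors and state their properties. We prove Theorem \ref{thm:main} in \S\ref{ss:global}.

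\subsection{Quartic algebras and symplectic spaces}\label{ss:quartic}
Let $E$ be an \'etale quartic algebra over $\Q$; the same construction applies over any field of characteristic zero. Let $E^0$ be the trace zero subspace, and let $\fd$ be the different. Put $W=E/\Q$ and $W_\Z=\O_E/\Z$. Their duals are $E^0$ and $E^0\cap\fd^{-1}$. Fix a basis of $W_\Z$.

Let $\mathbf p\in W\otimes E$ correspond to the inclusion $E^0\to E$, and set
\[\cE=(W\otimes E)/E\mathbf p,\qquad[w,w']=\det(w,w',\mathbf p)\in E,\qquad\langle w,w'\rangle=\tr[w,w'].\]
The bracket identifies $\wedge^2W_\Z$ with $E^0\cap\fd^{-1}$. In particular $W$ is an isotropic subspace of the $8$-dimensional symplectic space $\cE$.

The lattice $E^0\cap\fd^{-1}$ generates $\fd^{-1}$ over $\O_E$. Otherwise duality would give $\mathfrak p^{-1}=\O_E+p^{-1}\Z$ for some prime $\mathfrak p$, and the right side is not an $\O_E$-module. Hence $\Lambda_0=\O_EW_\Z$ is self-dual, and $\Lambda_0\cap W=W_\Z$. Let $R=W^\perp/W$, and choose a symplectic basis of the image of $\Lambda_0\cap W^\perp$ in $R$. Define
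\[x_E(r,y)=\tr([y,r]\,y)\qquad(r\in R,\ y\in W).\]

\begin{lemma}\label{lem:pair}
This is Bhargava's pair for $\O_E$. Isomorphisms $E\to E'$ correspond bijectively to elements $m\in M$ with $mx_E=x_{E'}$.
\end{lemma}
\begin{proof}
Put $\mathrm d(g,g')=(\det g')^6(\det g)^{-4}$, the determinant of $(g,g')$ on $N/[N,N]$. Then $\disc(mx)=\mathrm d(m)^{-1}\disc(x)$ and $\delta_P=|\mathrm d|^{5/2}$. An isomorphism of algebras induces a map $g$ on $W$, a similitude of multiplier $\det g$ on $\cE$, and a map $g'$ on $R$. The element $m=(g,g')$ satisfies $mx_E=x_{E'}$ and $\mathrm d(m)=(\det g)^2$.

Suppose that $E=\Q^4$. An element of $\Lambda_0\cap W^\perp$ amounts to four integral linear forms $l_i$ on $W$ with sum zero, where $l_i$ kills the $i$th idempotent. The associated quadratic form is $\sum y_il_i(y)$. With $y_4=0$, these are exactly the forms $c_1y_2y_3+c_2y_3y_1+c_3y_1y_2$ with $c_i\in\Z$ and $\sum c_i=0$. This pair has discriminant $1$.

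Comparing with the split algebra over $\overline\Q$, we find in general that $x_E$ has algebra $E$ and discriminant $\Delta_E$. It is integral, so it corresponds to $\O_E$. The last assertion holds because the geometric stabilizer of $x_E$ is $S_4$ \cite{WY}.
\end{proof}

An $\O_E$-lattice $\Lambda\subset\cE_p$ with a multiplier determines lattices $\Lambda\cap W$ in $W$ and $(\Lambda\cap W^\perp)/(\Lambda\cap W)$ in $R$. Let $m_\Lambda\in M(\Q_p)/M(\Z_p)$ carry the standard lattices to these.

\subsection{The residual representation}\label{ss:residual}
A \emph{frame} $\w=(w_1,w_2,w_3;w_4,w_5)$ consists of bases of $\Q_v^3$ and $\Q_v^2$. Let $\sigma_v=\sigma_v(u,t)$ be the representation of $M(\Q_v)$ on smooth functions $\xi$ from frames to $\tau_{2,v}\otimes\tau_v$ such that
\begin{equation}\label{eq:sigma}
\xi(\w b^{-1})=\omega(a)\Big|\frac{\det g}{\det g'}\Big|^{u+7/2}\Big|\frac{a^2}{\det g'}\Big|^{(t+2)/2}\big(\tau_2(g)\otimes\tau(g')\big)\xi(\w)
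\end{equation}
for $b=\big(\left(\begin{smallmatrix}g&*\\0&a\end{smallmatrix}\right),g'\big)$. Let $\mathcal I_v(u,t)$ consist of the smooth $f:G(\Q_v)\to\sigma_v$ with
\[f(\bar nmg)=|\mathrm d(m)|^{-1/2}\sigma_v(m)f(g),\]
where $\bar P=M\bar N$ is opposite to $P$. Write $\hat f(x)=\int_{N(\Q_v)}f(n)\psi(-\langle x,n\rangle)\,dn$, which lies in $\sigma_v$.

We use the following coordinates on cocharacters:
\begin{equation}\label{eq:kappa}
p^{-\kappa}=\big(\mathrm{diag}(p^{k_1},p^{k_2},p^{k_3}),\mathrm{diag}(p^{k_4},p^{k_0-k_4})\big),\qquad\kappa_i=k_i-k_0/2.
\end{equation}
If $\mathsf e_i$ is the standard basis, then
\[\alpha_1^\vee=\mathsf e_4,\quad\alpha_2^\vee=\tfrac12(-1,1,1,-1),\quad\alpha_3^\vee=\mathsf e_1-\mathsf e_2,\quad\alpha_4^\vee=\mathsf e_2-\mathsf e_3.\]
The \emph{level} of $\kappa$ is its $\alpha_2^\vee$-coefficient, $n(\kappa)=2(\kappa_1+\kappa_2+\kappa_3)$. The positive coroots are the $\mathsf e_i$, the $\mathsf e_i\pm\mathsf e_j$ with $i<j$, and the eight vectors $\frac12(\pm1,\pm1,\pm1,\pm1)$ of positive level. We have $\rho=\rho'+n$, where $\rho'=(4,3,2,1)$. Thus $\mathcal I(u,t)$ is the normalized induction of the cuspidal datum $\tau_2\boxtimes\omega\boxtimes\tau$ with exponent $(u,u,t,0)$.

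\begin{prop}\label{prop:residual}
For a holomorphic section $f$, the function $(u-1)(t-1)\Eis(f)$ is holomorphic at $(1,1)$. Its values $\mathcal F(f)$ there are square-integrable and span a copy of $\Pi$.
\end{prop}
\begin{proof}
There are six rays of positive relative roots. From the list of coroots, the numerators of the corresponding rank one intertwining operators are the partial $L$-functions
\begin{gather*}
L(u\pm t,\chi^2),\qquad L(u\pm\tfrac t2,\chi),\qquad\zeta(t)L(t,\chi^2)L(\tfrac t2,\chi)L(\tfrac t2,\chi^3),\\
\zeta_K(u)L(u,\chi^2)L(u,\chi^4)L(2u,\omega).
\end{gather*}
At $(1,1)$ the operator with parameter $u-t$ is on the unitary axis, so it is holomorphic. The others have positive parameter and tempered data, so their local factors at $S$ are holomorphic. The only poles of the constant terms through $(1,1)$ are therefore simple ones along $t=1$ and $u=1$. The same then holds for the Eisenstein series \cite[IV.1]{MW}.

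A Weyl element contributes to $\mathcal F(f)$ only if it makes both polar roots negative. These roots are positive multiples of $(1,1,0,0)$ and $(0,0,1,0)$, and the sum of these two vectors is $\mu=(1,1,1,0)$. So every exponent of $\mathcal F(f)$ is a negative combination of two independent positive roots. By Langlands' criterion, $\mathcal F(f)$ is square-integrable.

The shortest Weyl element taking $\mu$ to $-\mu$ contributes a multiple of the product of the local Langlands operators. This multiple is nonzero because $L(\frac12,\chi)L(\frac12,\chi^3)\neq0$. The span of the $\mathcal F(f)$ is thus a nonzero semisimple quotient of a tensor product of standard modules, so it is $\Pi$.
\end{proof}

\subsection{Local vectors}\label{ss:local}
Let $z\in E^0$ be invertible. The form $\tr(zab)$ makes
\[V_z=\{a\in E:\tr(za)=0\}/\Q\]
a quadratic plane. A volume form on $E$ determines one on $V_z$, by means of the vector $1$ and the functional $\tr(z\,\cdot)$. We use the volume form given by a basis of $\O_E$.

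Let $\cE_z$ be $E^2$ with bracket $z\det$. The plane $\ell=\Q^2$ is isotropic in it, and $Y_z=\ell^\perp/\ell$ equals $\Q^2\otimes V_z$. The identity map is a similitude $Y_{cz}\to Y_z$, and we use it to identify $I_v(t,Y_{cz})$ with $I_v(t,Y_z)$.

Now work over $\Q_v$, and view a frame $\w$ as a pair of bases of $W$ and $R$. Put $z(\w)=[w_1,w_2]/\langle w_4,w_5\rangle$. If $z=z(\w)$ is invertible, then $(w_1,w_2)$ identifies $\cE$ with $\cE_z$ up to a scalar in the bracket. The vector $w_3$ becomes a tensor in $Y_z$. This tensor has rank two, because the $[w_i,w_j]$ with $i<j\leq3$ are linearly independent. Note that $\PGL_2$ acts simply transitively on the lines in $Y_z$ spanned by tensors of rank two.

Suppose given a function $\eta(z)\in\tau_{2,v}\otimes I_v(t,Y_z)$ with $\eta(cz)=|c|^{-u-7/2}\eta(z)$. Set
\[\xi[\eta](\w)=\int_{\PGL_2(\Q_v)}\big(g\cdot\eta(z(\w))\big)(w_3;w_4,w_5)\,dg.\]
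This satisfies \eqref{eq:sigma}. It is also compatible with isomorphisms of algebras, since $z(\w)$ is unchanged when the bracket is rescaled.

For $p\notin S$, define
\[\eta_p(z)=\sum_{\Lambda\cap\ell=\Z_p^2}|\nu(\Lambda)|^{-u-7/2}\,\varphi_0\otimes f_{\Lambda_\ell}.\]
Here $\Lambda$ runs over $\O_E$-lattices in $\cE_z$ with a multiplier $\nu(\Lambda)\in\Q_p^\times$, and $\Lambda_\ell$ is the image of $\Lambda\cap\ell^\perp$ in $Y_z$. Sorting lattices by their intersection with $\ell$ and using \eqref{eq:sigma}, we find
\begin{equation}\label{eq:etap}
\xi[\eta_p]=\sum_{\Lambda\bmod\Q_p^\times}\sigma_p(m_\Lambda)\xi_0,
\end{equation}
where $\xi_0$ is the spherical vector.

\begin{definition}\label{def:test}
For $v\in S$, a \emph{test function} is a function $\eta(cz)=|c|^{-u-7/2}b(z)\,j_z(\eta^0)$, extended by zero. Here $z$ runs over a small slice through an invertible $z_0\in E_v^0$, transverse to the scalars, and
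\begin{itemize}
\item $b$ is smooth with compact support in the slice;
\item $j_z:V_{z_0}\to V_z$ is an analytic family of isometries;
\item $\eta^0$ is a finite sum of vectors $\varphi\otimes f$, where $\varphi\in\tau_{2,v}^+$, and $f$ is a flat section of $I_v(t,Y_{z_0})$ whose support lies in the rank two locus.
\end{itemize}
Then $\xi[\eta]$ is a smooth vector of $\sigma_v$, holomorphic in $(u,t)$.
\end{definition}

Let $e\in\cW_\lambda$ be invertible and isotropic, and put $z=\lambda e\bar e\in E^0$. Multiplication by $e$ is an isometry $\cW_z\to\cW_\lambda$. It induces an isometry $K\otimes V_z\to e^\perp/Ke$, again written $e$.

\begin{prop}\label{prop:local}\hfill
\begin{enumerate}
\item For $p\notin S$, the spherical section satisfies $\hat f_0(x_E)=\mathcal L_p\cdot\xi[\eta_p]$, where
\[\mathcal L_p^{-1}=L_p(1+\tfrac t2,\chi)L_p(1+\tfrac t2,\chi^3)L_p(1+u-\tfrac t2,\chi)L_p(1+u+\tfrac t2,\chi).\]
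\item For $p\notin S$ and $t=1$, there is a function $\eta_p'$ of the same homogeneity as $\eta_p$, equal to it in the $\PGL_2(\Q_p)$-coinvariants, such that
\[\pr_1\eta'_p(z)=\frac{L_p(u+\frac12,\chi)}{L_p(u+2,\chi^2)}\sum_{\fA\bmod K_p^1}\chi(a_\fA)|a_\fA|_K^{u+3/2}\,\varphi_0\otimes\one_{\fA_z}.\]
The sum is over self-dual $\O_{E_K}$-lattices in $\cW_z$. Here $\fA\cap K_p=a_\fA\O_K$, and $\fA_z$ is the image of $\fA\cap1^\perp$ in $K\otimes V_z$.
\item Let $v\in S$ and $t=1$. For each test function $\eta$ and each $\lambda$ with $\cW_\lambda\cong\cW_{0,v}$, there is a holomorphic section $F_{\eta,\lambda}$ of $I'_v(u)$ such that, for invertible $e$,
\[\int_{T_v}(sF_{\eta,\lambda})(e,\iota)\,ds=\vartheta_v\big((\iota e)_*\pr_1\eta(\lambda e\bar e)\big).\]
At $u=1$, the number $\alpha_v(\eta)=\alpha_v(F_{\eta,\lambda_v^0},F_{\eta,\lambda_v^0})$ does not depend on the choice of this section. If $E_v$ is admissible, then $\alpha_v(\eta)>0$ for some $\eta$.
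\end{enumerate}
\end{prop}
\begin{proof}
Part (1) follows from Theorem \ref{thm:jacquet} and \eqref{eq:etap}. Part (2) is proved in \S\ref{ss:eichler}, and part (3) in \S\ref{s:ram}.
\end{proof}

\subsection{Global Fourier coefficients}\label{ss:global}
Let $E$ be an admissible quartic field not containing $K$. Take test functions $\eta_v$ for $v\in S$, and put $\eta=\otimes_v\eta_v$. Define
\[Z(u,t)=\sum_\w\xi[\eta](\w)(1).\]
The sum has one rational frame for each rational plane $\langle w_1,w_2\rangle\subset W$, and vectors of $\tau_2\otimes\tau$ are viewed as cusp forms. Thus $Z$ is a value of an Eisenstein series on $M$. The series, including its sum over lattices, converges absolutely when $t$ and $u-t$ have large real parts; see the estimates before Theorem \ref{thm:jacquet}.

\begin{prop}\label{prop:Z}
We have
\[\big|\Res_{u=1}\Res_{t=1}Z\big|^2=C\,|\Delta_E|^{1/2}L(\tfrac12,\tau\otimes V_E)\prod_{v\in S}c_v(E_v)\alpha_v(\eta_v).\]
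\end{prop}
\begin{proof}
Planes in $W$ correspond to points $z\in\mathbb P(E^0)$, and each such $z$ is invertible because $E$ is a field. Fold the integral over $\PGL_2(\A)$ that defines $\xi[\eta]$. The resulting sum over $\PGL_2(\Q)$ is the sum over the rational rank two lines in $Y_z$. The remaining lines contribute zero by the support condition in Definition \ref{def:test}. Hence
\begin{equation}\label{eq:Z}
Z(u,t)=\sum_{z\in\mathbb P(E^0)}\int_{[\PGL_2]}(1\otimes\Eis)(\eta(z))(g,g)\,dg,
\end{equation}
where $\Eis$ is the Klingen Eisenstein series on $\GSp(Y_z)$.

Take $z$ primitive in $E^0\cap\fd^{-1}$, and expand $\eta(z)$ as a sum over lattices. Each multiplier has the form $1/h$ with $h$ a positive integer. The number of lattices with given $(z,h)$ is polynomially bounded in $\|z\|h$. In a suitable rational basis of $Y_z$, each term is $O((\|z\|h)^{-\operatorname{Re}u})$ times a translate of a fixed vector by an element of polynomially bounded height. Eisenstein series have moderate growth, locally uniformly in $t$ once their poles are cleared, and cusp forms decay rapidly. So when $\operatorname{Re}u$ is large, \eqref{eq:Z} continues termwise in $t$ to a neighborhood of $t=1$.

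Take the residue there. Since the integral is $\PGL_2(\A)$-invariant, we may replace $\eta_p$ by $\eta_p'$ for $p\notin S$; call the result $\eta'$. Apply Lemma \ref{lem:klingen}(3). As $cY_z=Y_{cz}$ and $\eta'(cz)=\eta'(z)$ for rational $c$, the sums over $c$ and $z$ combine. By the support property of $\tau_2^+$, the integrals over $[\PGL_2]$ and $[K^1]$ combine into one over $[\U(1,1)]$. We obtain
\[\Res_{t=1}Z=C\sum_{z\in(E^0\smallsetminus0)/\Nm K^\times}\vartheta(\pr_1\eta'(z))(1),\]
where $\vartheta$ is the lift \eqref{eq:vartheta} for $K\otimes V_z$. The term for $z$ vanishes unless $\cW_z\cong\cW_0$.

Group the $z$ by their class $\lambda$ modulo norms from $E_K$. Only finitely many classes occur, because $\cW_\lambda$ must have a self-dual $\O_{E_K}$-lattice $\fA_p$ at every $p\notin S$. The map $e\mapsto\lambda e\bar e$ identifies the $E_K^1$-orbits of isotropic lines in $\cW_\lambda$ with the $z$ in the class $\lambda$, and each line has stabilizer $K^1$. The self-dual $\O_{E_K}$-lattices at $p$ form a single $E^1_{K,p}$-orbit.

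Put $F_\lambda=\bigotimes_{v\in S}F_{\eta_v,\lambda}\otimes\bigotimes_{p\notin S}F_{\fA_p}$. Unfolding the torus period and using parts (2) and (3) of Proposition \ref{prop:local}, we get
\[\Res_{t=1}Z=C\,\frac{L^S(u+\frac12,\chi)}{L^S(u+2,\chi^2)}\sum_\lambda\int_{[T]}\Eis(F_\lambda).\]
Since $[T]$ is compact, this continues meromorphically in $u$. The ratio of $L$-functions is finite and nonzero at $u=1$. Now apply Proposition \ref{prop:period}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each $v\in S$ and each of the finitely many admissible quartic $\Q_v$-algebras $A$, use Proposition \ref{prop:local}(3) to choose a test function $\eta_A$ with $c_v(A)\alpha_v(\eta_A)=1$. At $v=\infty$, we compute $\alpha_v$ using a volume form on $A$ of discriminant $\pm1$. Put $\eta_A=0$ if $A$ is not admissible.

We choose $f_v$ supported in $\bar PN$, with compact support on $N$. Such sections are freely determined by their restrictions to $N$. At infinity, arrange that $\hat f_\infty(x_A)=\xi[\eta_A]$ for all three algebras $A$.

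At a finite $v\in S$, the orbits $M(\Z_v)x_A$ are disjoint, compact and open. Each $\xi[\eta_A]$ is fixed by an open subgroup independent of $(u,t)$. Partitioning the orbits finely enough, we can therefore arrange the following. The function $\hat f_v$ vanishes off these orbits, and for $x\in M(\Z_v)x_A$ we have $\hat f_v(x)=\sigma_v(m)\xi[\eta_A]$ for some $m\in M(\Z_v)$ with $mx_A=x$.

Take $f_p=f_0$ for $p\notin S$, and let $\mathcal F=\mathcal F(f)$. By the support condition at $2$, only the open cell contributes to the Eisenstein series on $N(\A)M(\R)$. Its Fourier coefficient thus unfolds to the product of the local integrals. In particular, the coefficient vanishes on $M(\R)$ unless $x$ is integral, and $a_E(\mathcal F)=0$ unless $E$ is admissible.

Let $E$ be admissible. The archimedean integral at $m_E$ equals
\[\delta_P(m_E)|\mathrm d(m_E)|^{-1/2}\sigma_\infty(m_E)\hat f_\infty(x_A)=|\Delta_E|^{-2}\sigma_\infty(m_E)\xi[\eta_A].\]
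By Lemma \ref{lem:pair}, at every $v\in S$ the vector $\sigma_v(m)\xi[\eta_A]$ is $\xi[\eta_v]$, where $\eta_v$ is the transport of $\eta_A$ along an isomorphism $A\to E_v$. With Proposition \ref{prop:local}(1), this gives
\[\Eis(f)_{x_E}(m_E)=C\,|\Delta_E|^{-2}\Big(\prod_{p\notin S}\mathcal L_p\Big)Z(u,t).\]
The product over $p$ converges absolutely near $(1,1)$.

At finite $v\in S$ we have $\alpha_v(\eta_v)=\alpha_v(\eta_A)$. At infinity, the volume form of $\O_E$ is $\pm|\Delta_E|^{-1/2}$ times that of $A$. This multiplies the measure on $K\otimes V_z$ by $|\Delta_E|^{-1}$. It therefore multiplies the Schwartz function representing a given vector of $\Omega(Y_z)$ by $\pm|\Delta_E|^{1/2}$, so $\alpha_\infty(\eta_\infty)=|\Delta_E|\,\alpha_\infty(\eta_A)$. Proposition \ref{prop:Z} now yields
\[|\mathcal F_{x_E}(m_E)|^2=C\,|\Delta_E|^{-4+\frac12+1}L(\tfrac12,\tau\otimes V_E).\]
Rescaling $\mathcal F$ finishes the proof.
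\end{proof}

\section{Unramified local integrals}\label{s:unram}
In this section $p\geq5$, and $E$ is any \'etale quartic $\Q_p$-algebra. We evaluate the Jacquet integral in \S\ref{ss:jacquet}. In \S\ref{ss:eichler} we pass from symplectic to Hermitian lattices.

\subsection{The Jacquet integral on $\mathsf F_4$}\label{ss:jacquet}
We allow an arbitrary unramified character of the maximal torus, written $p^{-\kappa}\mapsto X^\kappa$. Elements of $M(\Q_p)/M(\Z_p)$ are pairs $\mathbf B=(B_3,B_2)$ of lattices in $W$ and $R$, up to simultaneous scaling.

An integral frame $\w$ determines flags in $W$ and $R$. Let $k_1,k_2,k_3$ and $k_4,k_0-k_4$ be the valuations of the graded pieces of $B_3$ and $B_2$, and define $\kappa(\mathbf B,\w)$ by \eqref{eq:kappa}. Its level $n(\mathbf B)$ does not depend on $\w$. The translate of the spherical vector by $\mathbf B$ is the function
\[\xi_{\mathbf B}(\w)=p^{-\rho'(\kappa)}X^\kappa,\qquad\kappa=\kappa(\mathbf B,\w).\]
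We normalize the spherical section $f_0$ on $G$ as in \S\ref{ss:residual}. Our formulas are identities of formal series, and they converge when the central parameter is large.

Let $\Lambda$ be an $\O_E$-lattice with multiplier $p^{k_0}$, scaled so that $k_0\in\{0,1\}$. Then $\wedge^2(\Lambda\cap W)$ is contained in $p^{k_0}\wedge^2W_{\Z_p}$, with index $p^{n(m_\Lambda)}$. It follows that $n(m_\Lambda)\geq0$, and that $\kappa_1+\kappa_2\geq0$ for every frame. Since $\Lambda\supset\O_E(\Lambda\cap W)$, there are $p^{O(n)}$ lattices of level $n$, and $\Lambda_0$ is the only one of level $0$.

\begin{theorem}\label{thm:jacquet}
Let $\mathcal L=\prod(1-p^{-1}X^\beta)$, where $\beta$ runs over the eight positive coroots of odd level. Then
\[\hat f_0(x_E)=\mathcal L\sum_{\Lambda\bmod\Q_p^\times}\xi_{m_\Lambda}.\]
\end{theorem}

For the data of \S\ref{ss:residual}, $\mathcal L$ specializes to $\mathcal L_p$. The theorem rests on the following functional equation. Put $X_2=X^{\alpha_2^\vee}$.

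\begin{lemma}\label{lem:fe}
Let $\w$ be an integral frame with $a=x_E(w_4,w_1)\neq0$. Evaluate either side of Theorem \ref{thm:jacquet} at $\w$, and divide by $1-p^{-1}X_2$. The coefficients of the resulting series are invariant under
\[\kappa\mapsto\kappa^*=\kappa+(\ord a-\alpha_2(\kappa))\alpha_2^\vee.\]
\end{lemma}
\begin{proof}
\emph{The left side.} After translating by $M(\Z_p)$, we may assume that $\w$ is the standard frame. The character restricts to the root group of $\alpha_2$ as $\psi(a\,\cdot)$, up to a unit. Integrate over this root group first, and use the Iwasawa decomposition for the rank one parabolic attached to $\alpha_2$. The inner integral is an unramified Whittaker function of rank one. So it is a multiple of
\[(1-p^{-1}X_2)\,X^\kappa\big(1+X_2+\dots+X_2^{\ord a-\alpha_2(\kappa)}\big)\]
for some $\kappa$, with an empty sum read as zero. Each such expression has the required symmetry.

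\emph{The right side.} Lift $w_4$ to $\Lambda_0\cap W^\perp$. Then $W_4=W+\Q_pw_4$ is Lagrangian, and $k_1,\dots,k_4$ are the valuations of the graded pieces of $\Lambda\cap W_4$. A lattice in $W_4$ has $p^{3d_1+2d_2+d_3}$ sublattices whose valuations are larger by $(d_1,\dots,d_4)$. Therefore
\begin{equation}\label{eq:sub}
\prod_{i=1}^4(1-p^{-1}X^{\mathsf e_i})^{-1}\sum_\Lambda\xi_{m_\Lambda}(\w)=\sum_{(B,k_0)}c(B,k_0)\,p^{-\rho'(\kappa)}X^\kappa.
\end{equation}
Here $B$ runs over all lattices in $W_4$, we identify $(B,k_0)$ with $(pB,k_0+2)$, and $\kappa$ is formed from $k_0$ and the valuations of $B$. The coefficient $c(B,k_0)$ counts the $\O_E$-lattices of multiplier $p^{k_0}$ that contain $\O_EB$. It depends only on the fractional ideal $p^{-k_0}[B,B]\O_E$.

The elements $[w_2,w_3]$, $[w_3,w_1]$, $[w_1,w_2]$ form the basis dual to $w_1,w_2,w_3$, up to a common unit that we absorb into $a$. By the definition of $x_E$, the coefficient of $[w_2,w_3]$ in $[w_1,w_4]$ is $a$. After adding an integral combination of $w_2$ and $w_3$ to $w_4$, we may thus assume that
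\[[w_1,w_4]=a[w_2,w_3].\]

Let $b$ be the symplectic form on $W_4$ with $b(w_1,w_4)=a$ and $b(w_2,w_3)=-1$, the other pairings of basis vectors being zero. Let $B^\vee$ denote the dual lattice for $b$. Let $s$ be the involution of $\wedge^2W_4$ that exchanges $w_1\wedge w_4$ with $a\,w_2\wedge w_3$ and fixes the other $w_i\wedge w_j$. Then
\[\wedge^2B^\vee=a^{-1}p^{-(k_1+\dots+k_4)}\,s(\wedge^2B).\]
Indeed, this is immediate for diagonal lattices, $s$ commutes with $\Sp(b)$, and every lattice is an $\Sp(b)$-translate of a diagonal one.

The bracket is invariant under $s$. Hence the involution
\[(B,k_0)\mapsto(B^\vee,\ k_0-k_1-\dots-k_4-\ord a)\]
preserves $c$. The valuations of $B^\vee$ are $(-k_4-\ord a,-k_3,-k_2,-k_1-\ord a)$. Since $\alpha_2(\kappa)=-\kappa_1+\kappa_2+\kappa_3-\kappa_4$, the involution sends $\kappa$ to $\kappa^*$. As $\rho'(\alpha_2^\vee)=0$, the series \eqref{eq:sub} has the required symmetry.

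Finally, the series in the lemma is \eqref{eq:sub} times $\prod(1-p^{-1}X^\beta)$, where $\beta$ runs over the eleven short positive coroots other than $\alpha_2^\vee$. The reflection in $\alpha_2$ permutes these coroots.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jacquet}]
Each side is a linear combination of the $\xi_{\mathbf B}$ of nonnegative level, with finitely many terms at each level and with coefficients independent of $X$. For the left side this follows from the Iwasawa decomposition. For the right side it follows from the Satake isomorphism, because $\mathcal L$ is invariant under the Weyl group of $M$. On both sides the level zero part is $\xi_0$.

Suppose that the difference $\sum h(\mathbf B)\xi_{\mathbf B}$ is nonzero, and let $n\geq1$ be its smallest level. For any $\mathbf B$, define $\kappa^-(\mathbf B)$ from the elementary divisors of $B_3$ and $B_2$, listed in increasing order. Order the cocharacters of level $n$ lexicographically. Then $\kappa(\mathbf B,\w)\geq\kappa^-(\mathbf B)$ for every $\w$. Equality holds exactly when
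\begin{equation}\label{eq:adapted}
B_3=\langle p^{k_1}w_1,p^{k_2}w_2,p^{k_3}w_3\rangle,\qquad B_2=\langle p^{k_4}w_4,p^{k_0-k_4}w_5\rangle
\end{equation}
with nondecreasing exponents. In that case $\w$ and $\kappa$ determine $\mathbf B$.

Choose $\mathbf B$ of level $n$ with $h(\mathbf B)\neq0$ and with $\kappa=\kappa^-(\mathbf B)$ minimal. Let $\w$ be any integral frame satisfying \eqref{eq:adapted}. No other term contributes to the coefficient of $X^\kappa$ at $\w$, so this coefficient is nonzero. By Lemma \ref{lem:fe} and the minimality of $n$, we must have $\ord x_E(w_4,w_1)\geq\alpha_2(\kappa)$. Equivalently,
\[\ord x_E(p^{k_4}w_4,p^{k_1}w_1)\geq k_1+k_2+k_3.\]

As $\w$ varies, $p^{k_1}w_1$ takes every value in $B_3$ outside a proper subspace modulo $p$, and likewise $p^{k_4}w_4$ in $B_2$. A nonzero form of bidegree $(1,2)$ over $\mathbb F_p$ cannot vanish on such a set. Otherwise its product with two linear forms would be a nonzero polynomial, of degree at most $3<p$ in each variable, that vanishes everywhere.

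Hence $m^{-1}x_E$ is integral, where $m\in M(\Q_p)$ represents $\mathbf B$. Its discriminant has valuation $\ord\Delta_E-2n$. By \cite{Bh04}, $E$ then contains an order whose discriminant has smaller valuation than that of $\O_E$, which is impossible.
\end{proof}

\subsection{From symplectic to Hermitian lattices}\label{ss:eichler}
Let $p\notin S$, and let $z\in E^0$ be invertible. We work in $\Omega(\cE_z)=\mathcal S(\cW_z)$. The next lemma is a form of Eichler's commutation relation for binary theta series.

\begin{lemma}\label{lem:eichler}
For $a\in K_p^\times$ we have
\[\sum_\Lambda\phi_{\Lambda,a}=|a|_K^{-2}\sum_\fA\one_\fA.\]
Here $\Lambda$ runs over the $\O_E$-lattices of multiplier $\Nm(a)^{-1}$ containing $\O_E^2$, and $\fA$ runs over the self-dual $\O_{E_K}$-lattices containing $a$.
\end{lemma}
\begin{proof}
The constant $|a|_K^{-2}$ is $\vol(a\O_{E_K})^{-1/2}$. After dividing by it, both sides factor over the fields composing $E$. Consider one such field, with uniformizer $\varpi$, residue cardinality $q$, and $z\fd\Nm(a)=(\varpi^k)$. Both sums are empty if $k<0$, so let $k\geq0$.

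The lattices $\Lambda$ are spanned by $\varpi^{-j}(e_1+be_2)$ and $\varpi^{j-k}e_2$, where $0\leq j\leq k$ and $b\in(\varpi^{j-k})/(\varpi^{2j-k})$. Use \eqref{eq:phi} and sum over the $q^j$ values of $b$. The left side at the point $ay$ becomes
\[\sum_{j=0}^k(\pm1)^j\,\one[\varpi^jy\text{ and }\varpi^jy\bar y\text{ are integral}],\]
with the plus sign when $E_K/E$ is split and the minus sign when it is inert.

In the inert case, let $i=\max(0,-\ord y)$. The sum runs over $2i\leq j\leq k$. It equals $1$ if $k$ is even and $i\leq k/2$, and it equals $0$ otherwise.

In the split case, define $i_1,i_2$ in the same way from the two components of $y$. The sum equals $\max(0,k+1-i_1-i_2)$. This is the number of ways to write $k=j_1+j_2$ with $j_1\geq i_1$ and $j_2\geq i_2$.

In both cases we obtain the number of $\fA$ containing $a$ and $ay$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}(2)]
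Write $d_\Lambda=\det(\Lambda\cap\ell)$, and put
\[\eta''_p(z)=\sum_{\Lambda\supset\O_E^2}|\nu(\Lambda)|^{-u-7/2}\,\omega(d_\Lambda)|d_\Lambda|\;\varphi_0\otimes f_{\Lambda_\ell}.\]
Each $\Lambda$ here equals $g^{-1}\Lambda'$, with $g\in\mathrm M_2(\Z_p)$ and $\Lambda'\cap\ell=\Z_p^2$. In the coinvariants we may move $g$ to the first tensor factor. Since $\eta_p(z)$ is $\GL_2(\Z_p)$-invariant and
\[\int_{\mathrm M_2(\Z_p)}\omega(\det g)|\det g|^{u+5/2}\,g\varphi_0\,d^\times g=L_p(u+2,\chi^2)\varphi_0,\]
we can take $\eta_p'=L_p(u+2,\chi^2)^{-1}\eta_p''$.

Define $\red:\Omega(\cE_z)\to\Omega(Y_z)$ by $\red\phi(y)=\int_{K_p}\phi(y+b)\,db$. This is reduction along $\ell$, and
\[\red\phi_{\Lambda,a}=\omega(d_\Lambda)|d_\Lambda|\,|a|_K\,\phi_{\Lambda_\ell,a}.\]
For $\Lambda=e_1B\oplus e_2B'$ this follows from \eqref{eq:phi}. It follows for all $\Lambda$ by equivariance under the parabolic subgroup stabilizing $\ell$. Lemmas \ref{lem:klingen}(2) and \ref{lem:eichler} now give
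\[\pr_1\eta''_p(z)=\varphi_0\otimes\sum_{(a\O_K,\fA)}\chi(a)|a|_K^{u+1/2}\red\one_\fA,\]
where the sum is over pairs with $a\in\fA$, modulo $K_p^1$. For fixed $\fA$, the sum over $a$ equals $L_p(u+\frac12,\chi)\chi(a_\fA)|a_\fA|_K^{u+1/2}$. Finally, $\red\one_\fA=|a_\fA|_K\one_{\fA_z}$.
\end{proof}

\section{Ramified and archimedean test vectors}\label{s:ram}
Fix $v\in S$, take $t=1$, and drop the subscript $v$. We prove Proposition \ref{prop:local}(3). The section $F_{\eta,\lambda}$ is constructed in \S\ref{ss:transfer}, and nonvanishing is proved in \S\ref{ss:nonzero}.

\subsection{Transfer of test functions}\label{ss:transfer}
Let $\mathcal U$ be the set of isotropic lines in $\cW_\lambda$ that are spanned by invertible elements. It is open and has full measure. The group $T$ acts on it freely and properly, and $e\mapsto\lambda e\bar e$ identifies the quotient with
\[\{z\in E^0:z/\lambda\text{ is a norm from }E_K^\times\}/\Nm K^\times.\]

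Put $\Phi_\eta(e,\iota)=\vartheta((\iota e)_*\pr_1\eta(\lambda e\bar e))$. This function is $T$-invariant, and we claim that it satisfies \eqref{eq:F}. Let $c=\Nm a$. The measure on $K\otimes V_{cz}$ is $|c|^{-2}$ times the measure on $K\otimes V_z$. So the identity similitude $Y_{cz}\to Y_z$ acts on Schwartz functions by $\chi(a)|c|^{-2}a_*$, where $a_*\phi(y)=\phi(a^{-1}y)$. Therefore
\[a_*\pr_1\eta(cz)=\chi(a)^{-1}|c|^{2-u-7/2}\pr_1\eta(z),\]
which is the claim.

The support of $\Phi_\eta$ is compact modulo $T$. Choose $\beta\in C_c^\infty(\mathcal U)$ whose integral over $T$ equals $1$ on this support, and set $F_{\eta,\lambda}=\beta\Phi_\eta$.

\subsection{Nonvanishing}\label{ss:nonzero}
Take $u=1$ and $\lambda=\lambda^0$. Let $\bar\pi$ be the Hilbert completion of $\pi$, and write $\oint$ for the integral of a density over the isotropic lines.

\begin{lemma}\label{lem:w}
For each $F'\in I'(1)$ there is a continuous $T$-invariant $\bar\pi$-valued section $w$ over $\mathcal U$ such that $\alpha(F,F')=\oint(F,w)$ for all $F\in I'(1)$.
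\end{lemma}
\begin{proof}
We have $\langle F,F'\rangle=\oint(F,F^*)$, where $F^*\in I'(-1)$ is the image of $F'$ under a multiple of the intertwining operator. Put $w=\int_TsF^*\,ds$.

The norm of $F^*(e,\iota)$ is homogeneous of degree $-\frac12$ with respect to $|\cdot|_K$. For invertible $e$, the size of $se$ grows exponentially as $s\to\infty$ in $T$. So the integral defining $w$ converges in norm, locally uniformly on $\mathcal U$.

Moreover, $\oint\|sF\|\,\|F^*\|$ is bounded by a multiple of the positive spherical function of $\Ind(|\cdot|_K\boxtimes\one)$, evaluated at $s$. This decays exponentially because $1<\frac32$. Fubini's theorem now applies.
\end{proof}

In particular, $\alpha(F,F')$ depends only on the $T$-average of $F$ over $\mathcal U$. Hence $\alpha(\eta)$ is well defined.

\begin{lemma}\label{lem:dense}
Fix an invertible $z_0\in E^0$, and consider the map
\[\tau_2^+\otimes I(1,Y_{z_0})\to\bigoplus_c\bar\pi,\qquad\eta^0\mapsto(\vartheta(\pr_c\eta^0))_c,\]
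where $c$ runs over the classes with $K\otimes V_{cz_0}\cong\cV_0$. The vectors supported in the rank two locus have image dense in the image of this map.
\end{lemma}
\begin{proof}
Choose smooth functions $0\leq\beta_j\leq1$ on $\mathbb P(Y_{z_0})$, with support in the rank two locus, that tend to $1$ almost everywhere. Given $\varphi\otimes f$, put $f_j=(1-\beta_j)f$. By \eqref{eq:rallis}, it suffices to show that
\[\int_{\PGL_2^+}\langle g\varphi,\varphi\rangle\,\langle g\pr f_j,\pr f_j\rangle\,dg\longrightarrow0.\]

The image of $\pr$ is irreducible. So the second factor is a constant times the pairing of $gf_j$ with $\mathcal Mf_j$. Write this pairing as a double integral, and bound the matrix coefficients of the tempered representation $\tau$ by Harish-Chandra's function. The integrand is then dominated, independently of $j$, by an integrable function whose integral is a multiple of the spherical function of $\GSp_4$ with exponent $(1,0)$, evaluated at $g$.

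If $g$ has elementary divisors in ratio $r\geq1$, then this spherical function is $O(r^{-1+\varepsilon})$, and $\langle g\varphi,\varphi\rangle=O(r^{-1/2+\varepsilon})$. The Haar measure in Cartan coordinates is $O(r)\,d^\times r$. Dominated convergence finishes the proof.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:local}(3)]
Let $E$ be admissible. The proof of Proposition \ref{prop:period} shows that $\cW_{\lambda^0}\cong\cW_0$. Choose $F'$ with $\alpha(F',F')\neq0$. If $\chi^2=1$, then $v$ is a good prime by our hypotheses, and we take $F'=F_\fA$ for a self-dual $\O_{E_K}$-lattice $\fA$. This is allowed because $\alpha(F_\fA,F_\fA)$ is a nonzero multiple of a ratio of local $L$-factors.

The section $w$ of Lemma \ref{lem:w} is nonzero at some $e_0$. Put $z_0=\lambda e_0\bar e_0$. We claim that the vector with component $w(e_0,\iota)$ at $c=1$, and with zero at the other class if there is one, lies in the closure of the image in Lemma \ref{lem:dense}.

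If $\chi^2\neq1$, this holds because $\pr$ is surjective. If $\chi^2=1$, then $w(e_0,\iota)$ is a multiple of
\[\sum_{\fA\bmod K^1}\chi(a_\fA)|a_\fA|_K^{1/2}\,\vartheta(\varphi_0\otimes\one_{\fA_{z_0}}),\]
where $\fA$ runs over the self-dual $\O_{E_K}$-lattices in $\cW_{z_0}$. The lattices $\fA$ and $\bar\fA$ have the same coefficient, so the claim follows from Lemma \ref{lem:klingen}(1).

By Lemma \ref{lem:dense}, we can approximate this vector using some $\eta^0$ supported in the rank two locus. Form a test function $\eta$ from $\eta^0$, with $j_{z_0}=1$ and with $b\geq0$ of integral $1$. By Lemma \ref{lem:w},
\[\alpha(F_{\eta,\lambda},F')=\int_{T\backslash\mathcal U}(\Phi_\eta,w).\]
Let the support of $b$ shrink to $z_0$. The integral tends to a combination, with fixed positive coefficients, of the values of $(\Phi_\eta,w)$ with $b$ omitted, at the one or two points of $T\backslash\mathcal U$ above the line through $z_0$. By our choice of $\eta^0$, the value at $e_0$ is arbitrarily close to $\|w(e_0,\iota)\|^2$, and the other value is arbitrarily close to $0$. Thus $\alpha(F_{\eta,\lambda},F')\neq0$ for a suitable $\eta$. Since $\alpha$ is positive semidefinite, $\alpha(\eta)>0$.
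\end{proof}

\end{document}
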